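\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Ric}{\operatorname{Ric}}
\begin{document}

\title[Constant mean curvature surfaces across the horizon]{Constant mean curvature and isoperimetric surfaces across the Schwarzschild horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a closed, connected, embedded hypersurface of constant mean curvature in the doubled Schwarzschild manifold is either a sphere of symmetry or the union of a radial graph and its mirror image across the horizon. The proof uses Alexandrov reflection in an auxiliary spacetime, and applies to a general class of warped products. We deduce that the spheres of symmetry and one family of rotational spheres account for all stable hypersurfaces of this kind and, in dimension three, for all those of genus zero. Finally, we describe the isoperimetric regions of every volume in every dimension: they are balls below a critical volume and shells above it.
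\end{abstract}

\maketitle

\section{Introduction}

Alexandrov \cite{Alexandrov} introduced the method of moving planes to show that round spheres are the only closed, connected, embedded hypersurfaces of constant mean curvature in $\mathbb{R}^n$. The Schwarzschild manifold has too few reflections for this method, and the extension of his theorem to this space was obtained by other means. To state it, fix $n \geq 3$ and let $h$ be the solution of $h'' = \frac{n-2}{2} \, h^{1-n}$ with $h(0)=1$ and $h'(0)=0$. Then $h$ is even and $(h')^2 = 1-h^{2-n}$. Up to scaling, the doubled Schwarzschild manifold is
\[\bar{M} = S^{n-1} \times \mathbb{R}, \qquad \bar{g} = dr \otimes dr + h(r)^2 \, g_{S^{n-1}}.\]
The level sets of $r$ are called slices, and the slice $\{r=0\}$ is the horizon.

\begin{theorem}[S.~Brendle \cite{Brendle}]
\label{brendle}
A closed, connected, embedded hypersurface of constant mean curvature in $(\bar{M},\bar{g})$ which is disjoint from the horizon is a slice.
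\end{theorem}

The proof rests on a Heintze-Karcher inequality weighted by the static potential $h'$. This approach has been developed in several directions; see \cite{Li-Xia}, \cite{BFP}, \cite{Maggi-Santilli}, \cite{WWZ}, \cite{Bai-Xia}. It needs the potential to have a sign, and so it is confined to one side of the horizon. Indeed, the conclusion of Theorem \ref{brendle} fails for hypersurfaces that cross the horizon. Answering a question of Yau, Brendle and Eichmair \cite{BE} showed that $\bar{M}$ contains closed hypersurfaces of constant mean curvature other than the slices (see also \cite{Pacard-Xu}). These examples are not umbilic.

Our main result is an Alexandrov theorem for the whole manifold:

\begin{theorem}
\label{main}
Let $\Sigma$ be a closed, connected, embedded hypersurface of constant mean curvature in $(\bar{M},\bar{g})$. Then either $\Sigma$ is a slice, or $\Sigma$ is the boundary of a region of the form
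\begin{equation}
\label{bigraph}
\Omega = \{(q,r) : q \in D, \ |r| < \varphi(q)\}.
\end{equation}
Here, $D$ is a smooth domain in the horizon, and $\varphi$ is a positive smooth function on $D$ which tends to zero at $\partial D$.
\end{theorem}

The idea is as follows. If $\Sigma$ has mean curvature $(n-1)c$, we realize the relevant part of $\bar{M}$ as a spacelike hypersurface with second fundamental form $c \, \bar{g}$ in a Schwarzschild-deSitter spacetime whose cosmological constant depends on $c$. Then $\Sigma$ becomes marginally trapped. Where the usual static Killing field of this spacetime is spacelike, the reversals of the static time coordinate are reflections in a family of timelike mirrors. These are our moving planes. They do not preserve $\bar{M}$, so we compare $\Sigma$ with its mirror images by means of the causal relation. The argument does not use Theorem \ref{brendle}, and thus also gives a proof of that theorem by the maximum principle. It applies to more general warped products, as we explain in Section \ref{reflection}.

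Such umbilic slicings go back to McVittie \cite{McVittie}, and the relation between constant mean curvature and marginally trapped surfaces is well known (see e.g. \cite{FHO}). Null hypersurfaces were used in connection with Theorem \ref{brendle} by Wang, Wang, and Zhang \cite{WWZ}. We rely on Galloway's maximum principle for null hypersurfaces \cite{Galloway}.

Hypersurfaces of the form (\ref{bigraph}) need not be spheres; see the end of Appendix \ref{caps}. Under natural additional assumptions, however, we can identify them. We call a subset of $\bar{M}$ rotational if it is invariant under all rotations fixing some point $e \in S^{n-1}$, and we refer to $\{\pm e\} \times \mathbb{R}$ as its axis.

\begin{theorem}
\label{spheres}
For each $H>0$ there is, up to rotation, exactly one closed, connected, embedded rotational hypersurface $S_H \subset \bar{M}$ of mean curvature $H$ which meets its axis and is not a slice. It bounds a topological ball $B_H$. If $n=3$, then every embedded sphere of constant mean curvature in $\bar{M}$ is a slice or one of the spheres $S_H$.
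\end{theorem}

A hypersurface of constant mean curvature is called stable if the second variation of area is non-negative for all volume preserving variations.

\begin{theorem}
\label{stable}
For every $n \geq 3$, a closed, connected, embedded, stable hypersurface of constant mean curvature in $\bar{M}$ is a slice or one of the spheres $S_H$.
\end{theorem}

We next turn to the isoperimetric problem. Bray \cite{Bray} proved that the slices minimize area, under a volume constraint, in the homology class of the horizon. For regions of finite volume, the following is known:

\begin{theorem}[S.~Brendle, M.~Eichmair \cite{BE}]
\label{be}
Isoperimetric regions of every volume exist in $\bar{M}$, and they are bounded. Those of sufficiently large volume are bounded by two slices.
\end{theorem}

It is also shown in \cite{BE} that the boundary of any other smooth isoperimetric region is connected and meets the horizon. The shape and regularity of these regions, and the set of volumes for which they occur, were left undetermined. Let us call the region between two slices a shell.

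\begin{theorem}
\label{isoperimetric}
For every $n \geq 3$ there is a number $V_* \in (0,\infty)$ with the following property. Every isoperimetric region in $\bar{M}$ of volume $V<V_*$ is one of the balls $B_H$. For $V>V_*$, the isoperimetric region is a shell, which is unique up to reflection across the horizon. For $V=V_*$, both types occur, and no others. In particular, all isoperimetric regions are smooth.
\end{theorem}

The shells are described explicitly in Lemma \ref{shells}. We do not compute $V_*$, and we do not prove that a volume $V \leq V_*$ determines the parameter $H$ uniquely. For the cylinder $S^{n-1} \times \mathbb{R}$, where ordinary symmetrization is available, the isoperimetric problem was studied by Pedrosa \cite{Pedrosa}.

\section{Alexandrov reflection in warped product manifolds}
\label{reflection}

Let $(N,g_N)$ be a closed, connected manifold of dimension $n-1 \geq 2$ with $\Ric_N \geq (n-2) K g_N$ for some $K \in \mathbb{R}$. Let $M = N \times (-\bar{r},\bar{r})$ and $\bar{g} = dr \otimes dr + h(r)^2 \, g_N$, where $h$ is a smooth, positive, even function with the following properties:
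\begin{itemize}
\item[(H1)] $h''(0)>0$.
\item[(H2)] $h'>0$ on $(0,\bar{r})$.
\item[(H3)] $2 \, \frac{h''}{h} - (n-2) \, \frac{K-(h')^2}{h^2}$ is non-decreasing on $(0,\bar{r})$.
\item[(H4)] $\frac{h''}{h} + \frac{K-(h')^2}{h^2} > 0$ on $(0,\bar{r})$.
\end{itemize}
These are the conditions of \cite{Brendle}. They hold for the doubles of the deSitter-Schwarzschild and Reissner-Nordstr\"om manifolds. We put
\[f = h', \qquad k = h'/h, \qquad X = h \, \partial_r,\]
so that $\bar{D} X = f \, \bar{g}$. For $c>0$, let $r_c$ be the smallest positive solution of $k(r)=c$, with $r_c = \bar{r}$ if there is none. Given a hypersurface with unit normal $\nu$, we write $g$ for its metric, $A = \bar{D}\nu$ for its second fundamental form, and $H = \operatorname{tr} A$. The slices have $H=(n-1)k$ with respect to $\partial_r$. If $H=(n-1)c$ is constant, we define
\[w = c \, \langle X,\nu \rangle - f.\]

The goal of this section is the following generalization of Theorem \ref{main}:

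\begin{theorem}
\label{general}
Let $\Sigma$ be a closed, connected, embedded hypersurface of constant mean curvature in $(M,\bar{g})$ which is not a slice. Then $\Sigma$ bounds a region of the form (\ref{bigraph}), and its mean curvature $H=(n-1)c$ with respect to the outward normal is positive. Moreover, $|r|<r_c$ on $\Sigma$, and $w>0$ on $\Sigma \cap \{r>0\}$.
\end{theorem}

Let $\Sigma$ be as in the theorem. After a reflection, we may assume that $R := \max_\Sigma r \geq -\min_\Sigma r$. In particular, $R>0$. Every loop in $M$ can be pushed into $\{r>R\}$, so $\Sigma$ separates $M$ into two components. Let $\Omega$ be the one that does not contain $\{r>R\}$, and let $\nu$ be its outward normal. For the moment, $\Omega$ need not be relatively compact. Comparing $\Sigma$ with the slice $\{r=R\}$ and using the strong maximum principle, we obtain $c>k(R)>0$.

If $R<r_c$, we put $r_0=0$. Otherwise, we let $r_0$ be the largest solution of $k(r)=c$ in $(0,R)$. In either case, $k<c$ on $(r_0,R]$.

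\begin{lemma}
\label{umbilic}
No non-empty open subset of $\Sigma$ is umbilic.
\end{lemma}

\textbf{Proof.}
Suppose that $A=c \, g$ on a connected open set. Since $c>0$, we may assume that this set avoids the horizon. By the Codazzi equations, $\nu$ is an eigenvector of
\[\Ric = \Ric_N - \big( h h'' + (n-2) (h')^2 \big) \, g_N - (n-1) \, \frac{h''}{h} \, dr \otimes dr.\]
By (H4), $\partial_r$ spans the eigenspace of the smallest eigenvalue. Hence $\partial_r$ is either tangent or normal to $\Sigma$ on this set. If it is tangent, then $A(\partial_r,\partial_r)=0$ because the radial lines are geodesics, and this contradicts $c>0$. If it is normal, then $\Sigma$ shares an open set with a slice, and $\Sigma$ is a slice by unique continuation. \\

We now construct the spacetime. Since $h$ is even and satisfies (H1) and (H2), there is a smooth function $F$ on an open interval $I \subset (0,\infty)$ containing the range of $h$ such that $(h')^2 = F(h)$. Let
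\[U(s) = c^2 s^2 - F(s), \qquad \tilde{M} = \mathbb{R} \times I \times N, \qquad \tilde{g} = U(s) \, dv^2 + 2 \, dv \, ds + s^2 \, g_N.\]
We declare the null vector $\partial_s$ to be future directed. All causal curves will be future directed. Since $dv = \tilde{g}(\partial_s,\cdot)$, the function $v$ is non-increasing along causal curves.

On $M' = N \times (-r_c,\bar{r})$ we have $ch+f>0$. We identify $M'$ with a hypersurface in $\tilde{M}$ by setting
\[s = h(r), \qquad v = v(r) = \int_0^r \frac{1}{ch+f}.\]
Thus $M'$ is a graph $s=S(v)$ over an open interval $J$. If $r_c<\bar{r}$, then $ch+f$ vanishes at $-r_c$, and so $J$ is unbounded below. We say that a point lies above $M'$ if $v \in J$ and $s>S(v)$.

\begin{lemma}
\label{spacetime}
The hypersurface $M'$ has induced metric $\bar{g}$ and second fundamental form $c \, \bar{g}$ with respect to its future unit normal $T$. Along $M'$,
\begin{equation}
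\label{killing}
\partial_v = c \, X - f \, T.
\end{equation}
Moreover, $\Ric_{\tilde{g}}(Y,Y) \geq 0$ for every null vector $Y$ in the region $\{s \geq h(0)\}$.
\end{lemma}

\textbf{Proof.}
On $M'$ we have $U=(ch+f)(ch-f)$. It follows that
\[\partial_r = \frac{1}{ch+f} \, \partial_v + f \, \partial_s \quad \text{and} \quad T = -\frac{1}{ch+f} \, \partial_v + ch \, \partial_s\]
are orthogonal, with squared lengths $1$ and $-1$. This gives the induced metric and (\ref{killing}). Let $\Pi$ be the second fundamental form of $M'$. Restricting the Killing equation for $\partial_v$ to $M'$ gives $cf \, \bar{g} - f \, \Pi = 0$. Since $f \neq 0$ on a dense set, $\Pi = c \, \bar{g}$.

Let $Z$ be the component of $Y$ tangent to $N$. The formula for the Ricci tensor of a warped product gives
\begin{align*}
\Ric_{\tilde{g}}(Y,Y)
&= \Ric_N(Z,Z) - \Big( \frac{s^2}{2} \, U'' + \frac{n-3}{2} \, s \, U' - (n-2) \, U \Big) \, g_N(Z,Z) \\
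&\geq \frac{s^3}{2} \, \frac{d}{ds} \Big( \frac{F'}{s} - (n-2) \, \frac{K-F}{s^2} \Big) \, g_N(Z,Z).
\end{align*}
Since $F'(h)=2h''$, the right hand side is non-negative by (H3). \\

Causal curves can cross $M'$ only upwards. Hence a causal curve which starts on $M'$ and ends in $\{v \in J\}$ lies above $M'$ after its initial point. In particular, it stays in $\{s \geq h(0)\}$ and cannot return to $M'$.

Choose $s_1>h(R)$ such that $U>0$ on $(h(r_0),s_1)$. In the region $\mathcal{U} = \{h(r_0)<s<s_1\}$, the coordinate $\tau = v + \int U^{-1} ds$ puts the metric in the form
\[\tilde{g} = -U^{-1} \, ds^2 + U \, d\tau^2 + s^2 \, g_N.\]
Here $s$ is strictly increasing along causal curves, and the maps
\[\sigma_\lambda(\tau,s,q) = (2\lambda-\tau,s,q)\]
are isometries of $\mathcal{U}$ which preserve the time orientation. On $M' \cap \mathcal{U} \cap \{r>r_0\}$ we have $\frac{d\tau}{dr} = \frac{ch}{U} > 0$. Let $\tau_0 \geq -\infty$ be the limit of $\tau$ as $r \searrow r_0$. If $r_0=0$, then $U(h(0))>0$, and we choose the constant of integration so that $\tau_0=0$. In this case $\tau$ is an odd function of $r \in [-R,R]$, so $\sigma_0$ restricts to the reflection across the horizon.

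For $\lambda>\tau_0$, let
\[\Omega_\lambda = \{x \in \bar{\Omega} : r(x)>r_0, \ \tau(x)>\lambda\}.\]
We observe that $\sigma_\lambda(\Omega_\lambda)$ lies above $M'$. Indeed, if $x=(q,r) \in \Omega_\lambda$, then $\sigma_\lambda(x)$ has $s=h(r)$ and $v<v(r)$. If $r_0=0$, its $v$-coordinate exceeds $v(-r)$ because $\lambda>0$. If $r_0>0$, then $J$ is unbounded below and $r>r_c$. In both cases, the $v$-coordinate equals $v(r')$ for some $r' \in (-r_c,\bar{r})$ with $|r'|<r$, and $h(r')<h(r)$.

We say that $\lambda>\tau_0$ is \emph{admissible} if there is no timelike curve from $M' \setminus \Omega$ to $\sigma_\lambda(\Omega_\lambda)$. This replaces Alexandrov's condition that the reflected cap lies inside $\Omega$.

We will use three facts from Lorentzian geometry. For the first two, see \cite{ONeill}, Chapter 10. The third is the smooth case of \cite{Galloway}, Theorem 3.4. The expansion $\Theta$ of a null hypersurface is the trace of its null second fundamental form $\chi$ with respect to a future directed generator.
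\begin{itemize}
\item[(L1)] If a causal curve is not a reparametrized null geodesic, then its endpoints can be joined by a timelike curve.
\item[(L2)] If a null geodesic leaves a spacelike submanifold orthogonally and has a focal point before its endpoint, then there is a timelike curve from the submanifold to that endpoint. The same holds with time reversed.
\item[(L3)] Suppose that two smooth null hypersurfaces $\mathcal{N}_1$ and $\mathcal{N}_2$ meet at $z$, that $\mathcal{N}_1$ lies on the future side of $\mathcal{N}_2$ near $z$, and that $\Theta_1 \leq 0 \leq \Theta_2$. Then they coincide near $z$, and $\Theta_1=\Theta_2=0$ there.
\end{itemize}

By Lemma \ref{spacetime}, the null second fundamental form of $\Sigma \cap M'$ with respect to $L=T-\nu$ is $c \, g-A$, which is trace-free. Consider the null hypersurface generated by the geodesics through $\Sigma$ with velocity $L$, up to the first focal points. As long as $s \geq h(0)$, the Raychaudhuri equation gives
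\[\Theta' = -|\chi|^2 - \Ric_{\tilde{g}}(L,L) \leq -|\chi|^2.\]
Therefore,
\begin{equation}
\label{signs}
\Theta \leq 0 \ \text{to the future of $\Sigma$}, \qquad \Theta \geq 0 \ \text{to the past of $\Sigma$}.
\end{equation}
Moreover, if $\Theta$ vanishes at a second point of the generator through $p \in \Sigma$, then $\chi$ vanishes in between, so $p$ is an umbilic point. By Lemma \ref{umbilic}, this cannot happen for an open set of generators. The same statements apply to mirror images of pieces of $\Sigma$.

We first rule out interior contact.

\begin{proposition}
\label{interior}
If $\lambda$ is admissible, then there is no causal curve from $M' \setminus \Omega$ to $\sigma_\lambda(\Omega_\lambda)$.
\end{proposition}

\textbf{Proof.}
Suppose that $\gamma: [0,1] \to \tilde{M}$ is a causal curve from $y \in M' \setminus \Omega$ to $\sigma_\lambda(x)$, where $x \in \Omega_\lambda$. It is non-constant, since $\sigma_\lambda(x)$ lies above $M'$. By (L1), we may assume that it is a null geodesic.

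Up to a positive factor, $\gamma'(0) = T+e$ for a unit vector $e \in T_y M'$. Let $Y \in T_y M'$ point into $M' \setminus \bar{\Omega}$, and extend it by parallel transport. If $\langle e,Y \rangle > 0$, a variation with variation field $(1-t)Y$ deforms $\gamma$ into timelike curves from $M' \setminus \Omega$ to $\sigma_\lambda(x)$. Hence $\langle e,Y \rangle \leq 0$ for all such $Y$. This forces $y \in \Sigma$ and $e=-\nu$. The same argument at the other endpoint shows that $x \in \Sigma$ and that $\gamma'(1)$ is a positive multiple of $d\sigma_\lambda(L)$.

By (L2), the interior of $\gamma$ contains no focal point of $\Sigma$ or of $\sigma_\lambda(\Sigma \cap \Omega_\lambda)$. Thus small neighborhoods of $y$ and $\sigma_\lambda(x)$ in these two submanifolds generate smooth null hypersurfaces $\mathcal{N}_1$ and $\mathcal{N}_2$ near $z=\gamma(\frac{1}{2})$. The generators involved stay in $\{s \geq h(0)\}$, so (\ref{signs}) gives $\Theta_1 \leq 0 \leq \Theta_2$. By admissibility and (L1), there is no timelike curve from $\mathcal{N}_1$ to $\mathcal{N}_2$. Hence $\mathcal{N}_1$ lies on the future side of $\mathcal{N}_2$. By (L3), $\Theta_1$ vanishes near $z$. Consequently, $\Sigma$ is umbilic near $y$, contrary to Lemma \ref{umbilic}. \\

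We next rule out contact on the mirror.

\begin{proposition}
\label{boundary}
Let $\lambda$ be admissible, and let $p \in \Sigma$ satisfy $r(p)>r_0$ and $\tau(p)=\lambda$. Then $w(p)>0$.
\end{proposition}

\textbf{Proof.}
We work in a small neighborhood of $p$, and write $\zeta=(\tau,q)$, $\zeta^*=(2\lambda-\tau,q)$, and $s_0=s(p)$. Let $\mathcal{N}$ be the null hypersurface through $\Sigma$ generated by $L$. The lines $\{\zeta = \text{constant}\}$ are timelike, so $M'$ and $\mathcal{N}$ are graphs $s=m(\zeta)$ and $s=\phi(\zeta)$. The function $m-s_0$ has the sign of $\tau-\lambda$. Since $\mathcal{N}$ is null, $d\phi \neq 0$. At $p$, the differential of $s-\phi$ is a positive multiple of $-\tilde{g}(L,\cdot)$. By (\ref{killing}),
\[-\tilde{g}(L,\nu) = 1, \qquad -\tilde{g}(L,\partial_\tau) = w.\]
Hence $\Omega$ is the part of $M'$ over $\{\phi>m\}$, and $-\partial_\tau \phi$ is a positive multiple of $w$ at $p$.

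Let $G = \{\phi \geq s_0\}$. We claim that
\begin{equation}
\label{inclusion}
\zeta \in G, \ \tau(\zeta)>\lambda \quad \Longrightarrow \quad \zeta^* \in G.
\end{equation}
Let $z$ be the point over $\zeta$ at height $\min\{m,\phi\}(\zeta) \geq s_0$. Either $z$ belongs to $\Omega_\lambda$, or it lies on $\mathcal{N}$ below $M'$. In the second case, its generator later meets $\Sigma$ at a height greater than $s_0$, hence in $\Omega_\lambda$. Next, let $z'$ be the point over $\zeta^*$ at height $\max\{m,\phi\}(\zeta^*)$. Either $z'$ belongs to $M' \setminus \Omega$, or it lies on a generator of $\mathcal{N}$ to the future of $\Sigma$. If $\zeta^* \notin G$, then $z'$ has height less than $s_0$, and the vertical segment from $z'$ to $\sigma_\lambda(z)$ is timelike. By (L1), this contradicts admissibility. This proves (\ref{inclusion}).

It follows from (\ref{inclusion}) that $\partial_\tau \phi \leq 0$ at $p$, that is, $w(p) \geq 0$. Suppose that $w(p)=0$. Consider the cross-section $\Gamma = \mathcal{N} \cap \{s=s_0\}$, which we identify with $\partial G$. In suitable local coordinates $(q',q_{n-1})$ on $N$, we have $G = \{q_{n-1} \leq u(\tau,q')\}$, where $\partial_\tau u = 0$ at $p$. Put $u^*(\tau,q') = u(2\lambda-\tau,q')$. By (\ref{inclusion}), $u^* \leq u$ for $\tau \leq \lambda$.

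Let $T_0$ and $\Pi_0$ be the future unit normal and the second fundamental form of the spacelike hypersurface $\{s=s_0\}$. Let $\nu_0$ be the outward unit normal of $G$ in this hypersurface, and let $H_\Gamma$ be the corresponding mean curvature. Along $\Gamma$, the vector $T_0-\nu_0$ generates $\mathcal{N}$, and the associated expansion is
\[\Theta[u] = \operatorname{tr}_\Gamma \Pi_0 - H_\Gamma = a^{ij}(q',u,du) \, \partial_i \partial_j u + b(q',u,du).\]
The coefficients are smooth, and $(a^{ij})$ is positive definite. Since $\sigma_\lambda$ is an isometry preserving $\{s=s_0\}$, this operator commutes with the reflection $\tau \mapsto 2\lambda-\tau$. Now $\Gamma$ lies above $M'$ where $\tau<\lambda$ and below $M'$ where $\tau>\lambda$. Therefore, (\ref{signs}) gives
\[\Theta[u] \leq 0 \leq \Theta[u^*] \quad \text{for } \tau<\lambda.\]
Thus $u-u^*$ is a non-negative supersolution of a linear elliptic equation on a half-ball, and it vanishes together with its gradient at the boundary point corresponding to $p$. By the strong maximum principle and the Hopf lemma, $u=u^*$ near this point. Hence $\Theta$ vanishes on an open subset of $\Gamma \cap \{\tau<\lambda\}$. The generators through this set meet $\Sigma$ in an open set of umbilic points, contrary to Lemma \ref{umbilic}. \\

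\begin{proposition}
\label{all}
Every $\lambda>\tau_0$ is admissible.
\end{proposition}

\textbf{Proof.}
If $\lambda$ is large, then $\Omega_\lambda$ is empty. The set of admissible values is closed in $(\tau_0,\infty)$, because the existence of a timelike curve between two points is an open condition. It remains to show that this set is open. Suppose that $\lambda$ is admissible, that $\lambda_j \to \lambda$, and that $\gamma_j$ is a timelike curve from $y_j \in M' \setminus \Omega$ to $\sigma_{\lambda_j}(x_j)$, where $x_j \in \Omega_{\lambda_j}$. We may assume that $x_j \to x \in \bar{\Omega}$. Then $r(x)>r_0$ and $\tau(x) \geq \lambda$.

Causal curves cross the level set $\{s=h(R)\}$ only upwards, so $h(0) \leq s \leq h(R)$ along $\gamma_j$. In particular, $r(y_j) \leq R$. Since $v$ is monotone along $\gamma_j$, these curves lie in a fixed compact subset of $\{v \in J\}$. On this set, $|ds-C \, dv|_{\tilde{g}}^2 = -U-2C$ is negative for large $C$. When parametrized by $s-Cv$, the curves $\gamma_j$ are therefore uniformly Lipschitz. A subsequence converges uniformly to a causal curve, possibly constant, from a point $y \in M' \setminus \Omega$ to $\sigma_\lambda(x)$. Proposition \ref{interior} implies that $\tau(x)=\lambda$. Then $\sigma_\lambda(x)=x$ lies on $M'$, so the limit curve is constant and $x=y \in \Sigma$.

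By Proposition \ref{boundary}, $w(x)>0$. Extend the signed distance from $\Sigma$ in $M'$, taken negative in $\Omega$, to a smooth function $\psi$ on a neighborhood of $x$ in $\tilde{M}$ with $T\psi = 1+\varepsilon$ at $x$. Near $x$, the function $\psi$ has timelike gradient and increases along causal curves. Moreover, $\partial_\tau \psi = w-\varepsilon f > 0$ at $x$ if $\varepsilon>0$ is small. Since $\tau(x_j)>\lambda_j$, we obtain
\[0 \leq \psi(y_j) \leq \psi(\sigma_{\lambda_j}(x_j)) < \psi(x_j) \leq 0\]
for large $j$. This is a contradiction. \\

We can now finish the proof of Theorem \ref{general}. By Propositions \ref{boundary} and \ref{all}, we have $w>0$ on $\Sigma_+ = \Sigma \cap \{r>r_0\}$. We also note that if $\nu=\partial_r$ at a point where $r|_\Sigma$ is minimal, then $c \leq k(\min_\Sigma r)$ by comparison with a slice. There are two cases.

\textit{Case 1:} Suppose that $r_0>0$. At a boundary point of $\Sigma_+$ in $\Sigma$ we have $f=ch$ and $w \geq 0$, and hence $\nu=\partial_r$. Near such a point, $\Sigma$ is a graph $r=r_0+u$. The function $u$ solves a homogeneous linear elliptic equation, because the slice $\{r=r_0\}$ has the same mean curvature as $\Sigma$. Moreover, $du=0$ at every boundary point of $\{u>0\}$. This contradicts the Hopf lemma, applied to a ball in $\{u>0\}$ which touches the boundary. Therefore, $\Sigma_+=\Sigma$. At a lowest point of $\Sigma$, the inequality $w>0$ now gives $\nu=\partial_r$. This is impossible, since $k<c$ on $(r_0,R]$.

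\textit{Case 2:} Suppose that $r_0=0$. Then $|r| \leq R<r_c$ on $\Sigma$, and $k<c$ on $[-R,R]$. Hence $\nu=-\partial_r$ at a lowest point, and $\Omega$ is relatively compact. Let $x \in \bar{\Omega}$ satisfy $r(x)>0$. As $\lambda \searrow 0$, the points $\sigma_\lambda(x)$ approach the mirror image $\sigma_0(x) \in M'$ from above. By admissibility, $\sigma_0(x) \in \bar{\Omega}$. In particular, $\min_\Sigma r = -R$. We may therefore apply the whole argument to the mirror image of $\Sigma$, and we conclude that $\Omega$ is invariant under reflection across the horizon. It follows that $\Sigma$ meets the horizon orthogonally. Since $\langle \partial_r,\nu \rangle > 0$ on $\Sigma_+$, a radial ray issuing from the horizon can only cross $\Sigma_+$ transversally and outwards. Thus $\Omega$ has the form (\ref{bigraph}) with $D = \Omega \cap \{r=0\}$. This proves Theorem \ref{general}.

\section{Spheres and stable hypersurfaces in the doubled Schwarzschild manifold}

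From now on, we work in $(\bar{M},\bar{g})$. Given $e \in S^{n-1}$, we write the points of $S^{n-1}$ as $\cos\theta \, e + \sin\theta \, \omega$, where $\omega \in S^{n-2} \subset e^\perp$. Then
\[\bar{g} = dr^2 + h^2 \, d\theta^2 + \rho^2 \, g_{S^{n-2}}, \qquad \rho = h \sin\theta.\]
We denote the Jacobi operator by $\mathcal{L} = \Delta + |A|^2 + \Ric(\nu,\nu)$, and the quadratic form of $-\mathcal{L}$ by $Q$. Stability means that $Q \geq 0$ on functions with mean zero.

Fix $H=(n-1)c>0$. For each $a \in (0,r_c)$ there is a unique germ of a hypersurface of mean curvature $H$ which is rotational about $e$ and passes through $(e,a)$ with normal $\partial_r$. We continue its profile curve until $r$ or $w$ vanishes for the first time, and call the resulting hypersurface a \emph{cap} of height $a$. The following result is proved in Appendix \ref{caps}.

\begin{proposition}
\label{family}
Each cap is a graph over a geodesic ball in $S^{n-1}$. Moreover:
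\begin{itemize}
\item[(i)] There is exactly one height $a(c)$ for which the cap ends on the horizon and meets it orthogonally. This cap depends continuously on $c$, and $a(c) \to 0$ as $c \to \infty$.
\item[(ii)] Let $\mathcal{O}$ be the set of unit vectors $(x,\nu)$ with $0<r<r_c$ and $w>0$. Each $(x,\nu) \in \mathcal{O}$ is the normal of exactly one cap. The second fundamental form $A^*(x,\nu)$ of this cap at $x$ is smooth on $\mathcal{O}$, and it extends smoothly to a neighborhood of $\{r=0, \ \langle \partial_r,\nu \rangle = 0\}$.
\end{itemize}
\end{proposition}

\textbf{Proof of Theorem \ref{spheres}.}
We define $S_H$ as the union of the cap of height $a(c)$ and its mirror image. By uniqueness for the profile equation (\ref{ode}), this is a smooth embedded sphere. It bounds a ball
\begin{equation}
\label{containment}
B_H \subset \{|r| \leq a(c)\} \subset \{|r|<r_c\}.
\end{equation}
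Conversely, let $\Sigma$ be any hypersurface as in the first assertion. It is perpendicular to its axis wherever it meets it. By Theorem \ref{general}, it meets the axis at some height $a \in (0,r_c)$ with normal $\partial_r$, so it contains a cap. Since $w>0$ on $\Sigma \cap \{r>0\}$, this cap ends on the horizon, which $\Sigma$ meets orthogonally. Hence $a=a(c)$ and $\Sigma=S_H$.

Now let $n=3$, and let $\Sigma$ be an embedded sphere of constant mean curvature which is not a slice. We use Hopf's argument in the form given to it by G\'alvez and Mira \cite{Galvez-Mira}. The point is that, by Theorem \ref{general}, the normals of $\Sigma_+ = \Sigma \cap \{r>0\}$ lie in $\mathcal{O}$. We may therefore define
\[B = A - A^*(x,\nu).\]
This is a trace-free symmetric tensor on $\Sigma_+$ which is smooth up to the boundary. By the Codazzi equations, $\operatorname{div} A = \Ric(\nu,\cdot)$. By the chain rule, the divergence of $A^*(x,\nu)$ is an affine function of $A$ whose coefficients depend smoothly on $(x,\nu)$. Hence
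\[\operatorname{div} B = P_0(x,\nu) + P_1(x,\nu) \, B,\]
where $P_0$ and $P_1$ do not depend on the surface. Applying this identity to the caps, on which $B$ vanishes identically, gives $P_0=0$. Therefore, $|\operatorname{div} B| \leq C \, |B|$ on $\Sigma_+$.

Along the horizon, $\partial_r$ is a principal direction of both $A$ and $A^*$. Thus $B$ extends by reflection to a Lipschitz tensor on $\Sigma$. In a conformal coordinate $z$, the function $\Phi = B(\partial_z,\partial_z)$ satisfies $|\partial_{\bar{z}} \Phi| \leq C \, |\Phi|$ almost everywhere. By the similarity principle \cite{Vekua}, $\Phi$ is locally the product of a holomorphic function and a continuous function without zeros. If $B$ did not vanish identically, the quadratic differential $\Phi \, dz^2$ would have isolated zeros of positive order. On a sphere, these orders must add up to $-4$. Consequently, $B=0$.

Consider the cap tangent to $\Sigma$ at a highest point $p$. Along geodesics issuing from $p$ on either surface, the position, the velocity, and the normal satisfy the same system of ordinary differential equations, determined by $A^*$. Hence $\Sigma$ agrees with this cap near $p$. By analyticity, $\Sigma$ is rotational about the axis through $p$, and so $\Sigma=S_H$. \\

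For $n \geq 4$, stability implies rotational symmetry directly. As in \cite{BdCE}, the test functions come from conformal vector fields on a sphere. Here we use the spheres $S^{n-2}$ around a suitably chosen axis.

We include isoperimetric regions in the statement. Recall from \cite{Morgan} that the boundary of such a region is a smooth, stable hypersurface of constant mean curvature away from a closed singular set of dimension at most $n-8$.

\begin{proposition}
\label{axis}
Let $n \geq 4$, and let $\Omega \subset \bar{M}$ be a bounded region. Suppose that $\partial\Omega$ is a smooth stable hypersurface of constant mean curvature, or that $\Omega$ is isoperimetric. Then $\Omega$ is rotational and has smooth boundary.
\end{proposition}

\textbf{Proof.}
Let $\Sigma$ be the regular part of $\partial\Omega$. Choose $e \in S^{n-1}$ so as to minimize $\int_\Omega \operatorname{dist}_{S^{n-1}}(q,e)$. Differentiating with respect to $e$ gives $\int_\Omega \omega = 0$. For $1 \leq i \leq n-1$, the vector field $Y_i = \rho^2 \, \bar{\nabla} \omega_i$ is locally Lipschitz on $\bar{M}$, and $\operatorname{div} Y_i = -(n-2) \, \omega_i$. Hence the functions $\psi_i = \langle Y_i,\nu \rangle$ have mean zero on $\Sigma$.

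We regard $\psi$ as a map into $e^\perp$, and note that $\langle \psi,\omega \rangle = 0$. Let $\Psi = \omega \wedge \psi$, so that $|\Psi|=|\psi|$. Since $\omega_i Y_j - \omega_j Y_i$ is a Killing field, $\mathcal{L} \Psi = 0$. Let $b = |\psi|/\rho$ be the length of the component of $\nu$ tangent to $S^{n-2}$. Away from the axis, we have
\[|\nabla \omega|^2 = \frac{n-2-b^2}{\rho^2}, \qquad |\langle \nabla\omega,\psi \rangle|^2 = b^2 \, (1-b^2).\]
Using $\langle \omega,\nabla\psi \rangle = -\langle \nabla\omega,\psi \rangle$, we obtain
\begin{equation}
\label{gain}
|\nabla \Psi|^2 - |\nabla \psi|^2 = |\nabla\omega|^2 \, |\psi|^2 - 2 \, |\langle \nabla\omega,\psi \rangle|^2 = b^2 \, (n-4+b^2).
\end{equation}

There are compactly supported cutoff functions $\chi_j: \Sigma \to [0,1]$ such that $\chi_j \to 1$ almost everywhere and $\int_\Sigma |\nabla\chi_j|^2 \to 0$; see \cite{Morgan-Ritore}, Lemma 3.1. In the smooth case, we take $\chi_j=1$. The integral of $\chi_j \psi_i$ tends to zero, and it can be removed by subtracting a small multiple of a fixed smooth function with compact support. Stability then gives $\liminf_{j \to \infty} Q(\chi_j \psi_i) \geq 0$. On the other hand, (\ref{gain}) and $\mathcal{L}\Psi=0$ imply
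\[\sum_{i=1}^{n-1} Q(\chi_j \psi_i) = \int_\Sigma |\nabla\chi_j|^2 \, |\Psi|^2 - \int_\Sigma \chi_j^2 \, b^2 \, (n-4+b^2).\]
Therefore, $b=0$. The Killing fields of the rotations fixing $e$ are thus tangent to $\Sigma$, and $\Omega$ is rotational.

The singular set is invariant under these rotations, so by the dimension bound it lies on the axis. A tangent cone at a point of the axis is a rotational area minimizing boundary. Its link consists of minimal parallels of the unit sphere, so the cone is a hyperplane. Hence there are no singular points. \\

\textbf{Proof of Theorem \ref{stable}.}
Suppose that $\Sigma$ is not a slice. By Theorem \ref{main}, it bounds a region of the form (\ref{bigraph}). By stability, the second eigenvalue of $-\mathcal{L}$ is non-negative. Courant's theorem then shows that a non-trivial Jacobi field has at most two nodal domains. By Theorem \ref{spheres}, it suffices to prove that $\Sigma$ is rotational and meets its axis.

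\textit{Case 1:} Let $n \geq 4$. By Proposition \ref{axis}, $\Sigma$ is rotational. If it misses the axis, its profile is a closed curve. Let $\dot{r}$ be the derivative of $r$ with respect to arc length along this curve; it takes both signs. A rotation which tilts the axis induces the Jacobi field $h \, \dot{r} \, \omega_1$. This function has at least four nodal domains, which is impossible.

\textit{Case 2:} Let $n=3$. We use a nodal domain argument of a well known kind (cf. \cite{Souam}). Let $p$ be a highest point of $\Sigma$, and let $u$ be the Jacobi field induced by the rotations about the axis through $p$. Then $u(p)=0$ and $\nabla u(p)=0$. Suppose that $u$ is not identically zero. Near $p$, its nodal set divides $\Sigma$ into at least four sectors, on which $u$ has alternating signs \cite{Cheng}. The sets $\{u>0\}$ and $\{u<0\}$ are connected. Their projections to $S^2$ are disjoint, by (\ref{bigraph}) and because $u$ is even across the horizon. Joining two positive sectors and two negative sectors which separate each other, we obtain two closed curves in $S^2$ that meet only at the projection of $p$ and cross there. This contradicts the Jordan curve theorem. Hence $u=0$, and $\Sigma$ is rotational about the axis through $p$.

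\section{Isoperimetric regions of every volume}

\begin{proposition}
\label{dichotomy}
Every isoperimetric region in $\bar{M}$ is a shell or a ball $B_H$.
\end{proposition}

\textbf{Proof.}
Let $\Omega$ be isoperimetric. It is bounded by Theorem \ref{be}. Its boundary is smooth, by the regularity theory if $n=3$ and by Proposition \ref{axis} if $n \geq 4$. At a point where $|r|$ is maximal we see that $H=(n-1)c>0$. By Theorem \ref{stable}, each component of $\partial\Omega$ is either a copy of $S_H$ with its outward normal, or a slice in $\{|r| \geq r_c\}$ with the normal pointing away from the horizon.

The sphere $S_H$ carries a Jacobi field that changes sign, so its first eigenvalue is negative. By stability, at most one component is of this type. We can therefore choose a radial line which meets $\partial\Omega$ only in slices. Moving away from the horizon along this line, one can leave $\Omega$ but cannot enter it. If the line crosses the horizon outside $\Omega$, there are no slices in $\partial\Omega$, and $\Omega=B_H$. Otherwise, there is exactly one slice on each side of the horizon. In this case $\partial\Omega$ cannot also contain $S_H$, since the connected set $\{|r|<r_c\} \setminus \bar{B}_H$ would then lie in $\Omega$, contrary to the orientation of $S_H$. Hence $\Omega$ is a shell. \\

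Let $\hat{r}>0$ be defined by $h(\hat{r})^{n-2} = \frac{n}{2}$, and let $\hat{V}$ be the volume of $\{|r|<\hat{r}\}$.

\begin{lemma}
\label{shells}
Up to reflection, there is a unique shell $\{-r_1<r<r_2\}$ of least boundary area among all shells of volume $V$. If $V \leq \hat{V}$, then $r_1=r_2$. If $V>\hat{V}$, it is the unique shell of volume $V$ with $0<r_1<\hat{r}<r_2$ and $k(r_1)=k(r_2)$.
\end{lemma}

\textbf{Proof.}
A minimizing shell exists, and it satisfies $k(r_1)=k(r_2)$. Since $r_1+r_2>0$, both numbers are positive. Put $x=h^{-2}$ and $p=\frac{n}{2}$. Then $k^2 = x-x^p$ and $k' = p \, x^p - x$. Thus $k$ increases on $[0,\hat{r}]$, and it decreases to zero on $[\hat{r},\infty)$. Up to reflection, a critical shell with $r_1 \neq r_2$ therefore has $r_1<\hat{r}<r_2$, and it is determined by the common value $c \in (0,k(\hat{r}))$ of $k(r_1)$ and $k(r_2)$.

For such a shell, $x_1-x_2 = x_1^p-x_2^p$. Writing $x_1/x_2 = e^{2t}$ with $t>0$, we have
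\[\frac{x_1^p-x_2^p}{x_1^p+x_2^p} = \tanh(pt) < p \tanh t = p \, \frac{x_1-x_2}{x_1+x_2}.\]
This gives $k'(r_1)+k'(r_2)>0$. Consequently,
\[\frac{1}{|S^{n-1}|} \, \frac{dV}{dc} = \frac{h(r_1)^{n-1}}{k'(r_1)} - \frac{h(r_2)^{n-1}}{|k'(r_2)|} < 0.\]
Hence these shells attain each volume in $(\hat{V},\infty)$ exactly once, and no other volume. Finally, for $V>\hat{V}$ the symmetric shell is a strict local maximum of area, since $k'<0$ on its boundary. \\

Let $\mathcal{A}_0(V)$ and $H_0(V)$ be the boundary area and mean curvature of the shell in Lemma \ref{shells}. Both are continuous in $V$. Comparing minimizing shells of nearby volumes gives $\mathcal{A}_0' = H_0$. The next observation is the reason why there is only one transition.

\begin{lemma}
\label{slopes}
If $B_H$ has volume $V$, then $H>H_0(V)$.
\end{lemma}

\textbf{Proof.}
Suppose that $H=(n-1)c \leq H_0(V)$. Then the minimizing shell of volume $V$ satisfies $k(r_1)=k(r_2) \geq c$, so it contains $\{|r|<r_c\}$. By (\ref{containment}), its volume is greater than that of $B_H$, a contradiction. \\

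\textbf{Proof of Theorem \ref{isoperimetric}.}
Let $\mathcal{A}(V)$ denote the isoperimetric profile. Since the slices are mean convex, intersecting a region with a shell $\{|r|<t\}$ does not increase its perimeter. We may also add a small distant ball to any bounded region. Thus $\mathcal{A}(V) \leq \mathcal{A}(V+\varepsilon) \leq \mathcal{A}(V) + C \, \varepsilon^{\frac{n-1}{n}}$, and the function $E = \mathcal{A}_0 - \mathcal{A} \geq 0$ is continuous.

Let $\mathcal{B}$ be the set of volumes for which some ball $B_H$ is isoperimetric. By Proposition \ref{dichotomy}, $\mathcal{B}$ contains $\{E>0\}$. In particular, it contains all small volumes, since $\mathcal{A}_0 \geq 2 \, |S^{n-1}|$. By Theorem \ref{be}, $V_* = \sup \mathcal{B}$ is finite. If $V \in \mathcal{B}$, then pushing the boundary of an isoperimetric ball $B_H$ inwards gives $\mathcal{A}(V-\varepsilon) \leq \mathcal{A}(V) - H \varepsilon + o(\varepsilon)$. By Lemma \ref{slopes},
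\begin{equation}
\label{left}
E(V-\varepsilon) \geq E(V) + (H-H_0(V)) \, \varepsilon - o(\varepsilon) > E(V)
\end{equation}
for all small $\varepsilon>0$.

Suppose that $E(V_0)=0$ for some $V_0<V_*$, and choose $V_1 \in \mathcal{B}$ with $V_1>V_0$. By (\ref{left}), the maximum of $E$ on $[V_0,V_1]$ is positive. It is therefore attained at a point of $\mathcal{B} \cap (V_0,V_1]$, and this contradicts (\ref{left}). Hence $E>0$ on $(0,V_*)$, so only balls are isoperimetric in this range. For $V>V_*$ only shells are isoperimetric, and Lemma \ref{shells} gives uniqueness.

By continuity, $E(V_*)=0$, so a shell is isoperimetric at the volume $V_*$. Finally, consider isoperimetric balls $B_{H_j}$ with volumes $V_j \nearrow V_*$. The numbers $H_j$ are bounded away from zero by Lemma \ref{slopes}, and they are bounded above by Proposition \ref{family}(i). A subsequence of these balls converges to a ball $B_H$ with volume $V_*$ and boundary area $\mathcal{A}(V_*)$. This completes the proof.

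\appendix

\section{Rotational caps in the doubled Schwarzschild manifold}
\label{caps}

In this appendix, we prove Proposition \ref{family}. We parametrize the profile curve of a rotational hypersurface by arc length $\ell$, and write $\nu = \cos\alpha \, \partial_r + \sin\alpha \, h^{-1} \partial_\theta$. The principal curvatures are $\kappa_1 = \dot{\alpha} + k \cos\alpha$ and $\kappa_2 = k \cos\alpha + h^{-1} \cot\theta \sin\alpha$, the latter with multiplicity $n-2$. The equation $H=(n-1)c$ becomes
\begin{equation}
\label{ode}
\begin{gathered}
\dot{r} = -\sin\alpha, \qquad \dot{\theta} = \frac{\cos\alpha}{h}, \\
\dot{\alpha} = (n-1)(c-k\cos\alpha) - (n-2) \, \frac{\cot\theta \, \sin\alpha}{h}.
\end{gathered}
\end{equation}
The axis is a regular singular point. As usual, there is a unique smooth solution with $(r,\theta,\alpha)=(a,0,0)$ at $\ell=0$, and it depends smoothly on $a \in \mathbb{R}$ and $c$. It satisfies $\dot{\alpha}(0) = c-k(a)$.

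Let $a \in (0,r_c)$. As long as $r$ and $w = h \, (c\cos\alpha-k)$ are positive, we have $\cos\alpha>0$ and $c>k>0$. Hence
\[\frac{d}{d\ell} (\sin^{n-2}\theta \, \sin\alpha) = (n-1) \, \sin^{n-2}\theta \, \cos\alpha \, (c-k\cos\alpha) > 0.\]
Thus $\sin\theta$ and $\sin\alpha$ stay bounded away from zero once the curve has left the axis. It follows that the cap ends at a finite length $\ell_a$, and that the solution continues beyond $\ell_a$. On $(0,\ell_a]$ we have $0<\alpha \leq \frac{\pi}{2}$ and $0<\theta<\pi$, with $r$ strictly decreasing and $\theta$ strictly increasing. In particular, the cap is a graph over a geodesic ball, and we may regard $\theta$, $\alpha$, and $w$ as functions of $(r,a)$. Let $r_*(a)$ be the value of $r$ at $\ell_a$.

\begin{lemma}
\label{monotone}
We have $\partial_a \alpha(r,a)>0$ for $r_*(a) \leq r<a$. If $w$ vanishes at the end of the cap, then $\partial_r w>0$ there.
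\end{lemma}

\textbf{Proof.}
Since $\bar{D}X = f \, \bar{g}$, we have $\mathcal{L} \langle X,\nu \rangle = Hf - (n-1) \, \nu(f)$. The static equations $\bar{D}^2 f = f \Ric$ and $\bar{\Delta} f = 0$ give $\mathcal{L} f = |A|^2 f - H \, \nu(f)$. Therefore,
\[\mathcal{L} w = -f \, |A-c \, g|^2 \leq 0\]
on the cap. The second assertion now follows from the Hopf lemma.

Let $u$ be the Jacobi field obtained by varying $a$, so that $u(0)=1$. As long as $u>0$, we have
\[\frac{d}{d\ell} \big( \rho^{n-2} \, (w \dot{u} - u \dot{w}) \big) = -\rho^{n-2} \, u \, \mathcal{L} w \geq 0,\]
and so $u/w$ is non-decreasing. Hence $u>0$ on $[0,\ell_a)$. Next, let $\eta = h \sin\alpha$. The function $\eta \, \omega_1$ is the Jacobi field of a rotation, so $\mathcal{L} \eta = (n-2) \, \rho^{-2} \, \eta$. This gives
\[\frac{d}{d\ell} \big( \rho^{n-2} \, (u \dot{\eta} - \eta \dot{u}) \big) = (n-2) \, \rho^{n-4} \, u \, \eta > 0\]
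on $(0,\ell_a)$. Consequently, $\frac{d}{d\ell}(u/\eta)<0$ on $(0,\ell_a]$. In the variables $(r,a)$, we have $\partial_a \theta = u/\eta$ and $h \, \partial_r \theta = -\cot\alpha$. Thus $-\partial_a \cot\alpha = h \, \partial_r (u/\eta) > 0$. \\

By Lemma \ref{monotone}, whichever of $r$ and $w$ vanishes at $\ell_a$ does so transversally. Hence $\ell_a$ is continuous in $(a,c)$, and so is
\[\mu(a) = r(\ell_a) - w(\ell_a).\]
Note that $r_*(a) = \max\{\mu(a),0\}$, and that $\mu(a)=0$ if and only if the cap ends on the horizon and meets it orthogonally.

\begin{lemma}
\label{shooting}
The function $\mu$ is strictly increasing on $(0,r_c)$. It is negative for small $a$, and it tends to $r_c$ as $a \to r_c$.
\end{lemma}

\textbf{Proof.}
By Lemma \ref{monotone}, $\partial_a w<0$ at the end of the cap. Where $\mu<0$, we have $\mu(a)=-w(0,a)$, which is strictly increasing. Near a value of $a$ with $\mu \geq 0$, the function $w(\cdot,a)$ has a simple zero which increases strictly with $a$. If this zero is non-negative, it equals $\mu(a)$; otherwise $\mu(a)<0$. This proves the monotonicity.

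The solution with $a=0$ has $r<0<w$ for small $\ell>0$. Hence $\mu(a)<0$ for small $a>0$.

If $r_c=\infty$, then the solution converges as $a \to \infty$ to a Euclidean sphere of radius $1/c$, on which $\alpha=c\ell$. Therefore $\ell_a<2/c$ for large $a$, and $r_*(a) \to \infty$. If $r_c<\infty$, the solution with $a=r_c$ is a slice. Fix a small $\varepsilon>0$. For $a$ close to $r_c$, the solution reaches $\theta=\pi-\varepsilon$ while $r>r_c-\varepsilon$. On the remaining part of the cap, if there is one, (\ref{ode}) gives $\dot{\alpha} \geq -\frac{\cot\varepsilon}{h(r_c)} \, \dot{r}$. Since $0 \leq \alpha \leq \frac{\pi}{2}$, we obtain $r_*(a) \geq r_c - \varepsilon - \frac{\pi}{2} \, h(r_c) \tan\varepsilon$. \\

\textbf{Proof of Proposition \ref{family}.}
By Lemma \ref{shooting}, $\mu$ has a unique zero $a(c)$, which is continuous in $c$. If we take $a=3/c$, rescale by $c$, and let $c \to \infty$, the solution again converges to a Euclidean sphere. Hence $\ell_a<2/c$ and $\mu(a)>0$ for large $c$, so that $a(c)<3/c$. This proves (i).

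Fix $r \in (0,r_c)$. As $a$ increases from $r$ to $\mu^{-1}(r)$, the angle $\alpha(r,a)$ increases strictly from $0$ to the value at which $w=0$. Caps of any other height do not reach the level $r$. Hence each element of $\mathcal{O}$ determines $a$ and $\ell$, and therefore also the axis of the cap. By Lemma \ref{monotone}, the map $(a,\ell) \mapsto (r,\alpha)$ is a local diffeomorphism for $0<\ell \leq \ell_a$. It follows that
\[A^* = \kappa_2 \, g + \frac{\kappa_1-\kappa_2}{\sin^2\alpha} \, dr \otimes dr\]
is smooth where $\alpha>0$. Using the endpoint of the cap of height $a(c)$, we see that it extends smoothly across $(r,\alpha)=(0,\frac{\pi}{2})$.

It remains to consider $\alpha=0$. The functions $r$, $\sin^2\alpha$, $\kappa_1$, and $\kappa_2$ are even in $\ell$, so they are smooth functions of $(a,\ell^2)$. The map $(a,\ell^2) \mapsto (r,\sin^2\alpha)$ has Jacobian $(c-k(a))^2 \neq 0$ at $\ell=0$, and $\kappa_1-\kappa_2$ vanishes there. Thus both coefficients of $A^*$ are smooth functions of $(r,\sin^2\alpha)$. Since $\sin^2\alpha = 1-\langle \partial_r,\nu \rangle^2$, this proves (ii). \\

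We finally note that (\ref{ode}) also produces examples which are not spheres. Start at $(r,\theta,\alpha) = (a,\frac{\pi}{2},0)$ with $\frac{1}{2H} \leq a \leq \frac{2}{H}$. After rescaling by $H$, the solution converges to a unit circle as $H \to \infty$. Hence $\alpha$ reaches $\frac{\pi}{2}$ transversally at $r = a-\frac{1}{H}+o(\frac{1}{H})$. For large $H$, we can choose $a$ so that this happens on the horizon. Reflecting across $\{r=0\}$ and $\{\theta=\frac{\pi}{2}\}$ then gives an embedded hypersurface of constant mean curvature diffeomorphic to $S^1 \times S^{n-2}$. Thus neither the genus assumption in Theorem \ref{spheres} nor the stability assumption in Theorem \ref{stable} can be omitted.

\end{document}
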